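# Continuity and Lipschitz regularity of vector-valued functions of least gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maps $u:\Omega\subset\mathbb R^n\to\mathbb R^N$ that locally minimize the total variation, with $n$ and $N$ arbitrary. We prove that the discontinuities of $u$ form at most countably many disjoint area minimizing hypersurfaces, on each of which both traces of $u$ are constant. The entire singular part of $Du$ is carried by a lamination of area minimizing hypersurfaces. We then prove that $u$ is Lipschitz near a given point unless it is constant on a generalized minimal hypersurface through that point. This is a counterpart, at the endpoint $p=1$, of Uhlenbeck's gradient bound for the $p$-Laplace system.

## 1. Introduction

The regularity theory of real-valued functions of least gradient rests on a theorem of Bombieri, De Giorgi and Giusti [BDG]: the super-level sets of such a function minimize perimeter. This underlies the solution of the Dirichlet problem in [SWZ]. Hakkarainen, Korte, Lahti and Shanmugalingam [HKLS] carried the theorem over to metric measure spaces and deduced that functions of least gradient are continuous outside their jump sets.

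For maps into $\mathbb R^N$ there is neither a coarea formula nor a comparison principle. The Euler–Lagrange system
$$\operatorname{div}\frac{Du}{|Du|}=0$$
is the case $p=1$ of the $p$-Laplace system, whose solutions are locally $C^{1,\alpha}$ for every $p>1$; see [U], [T], [AF]. At $p=1$ even continuity fails, since $u(x)=f(x_1)e$ is a minimizer for every monotone $f$ and every $e\in\mathbb R^N$. In this example $u$ is constant along minimal hypersurfaces. Our aim is to show that, in every dimension and codimension, this is the only mechanism by which a minimizer can fail to be Lipschitz.

We prove three results on an arbitrary map $u$ of least gradient. First, $u$ is locally the sum of a continuous $W^{1,1}$ map of least gradient and a superposition of maps $e\chi_E$, where the sets $E$ minimize perimeter and their boundaries do not cross (Theorem 4.1). Second, the set of discontinuities of $u$ is exactly a countable disjoint union of area minimizing hypersurfaces without boundary in $\Omega$. Across each of them $u$ jumps between two constant vectors (Theorem 5.1). Thus there are no junctions, no crack tips, and no jumps of varying size or direction. Third, if $u$ is not Lipschitz near $x_0$, then its level set through $x_0$ has positive lower $(n-1)$-density at $x_0$, and contains a set through $x_0$ that is minimal in the barrier sense (Theorem 6.1). For instance, a continuous injective map of least gradient is locally Lipschitz. We do not prove that the barrier minimal set of Theorem 6.1 is smooth.

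The closest earlier results are of two kinds. Gradient regularity for vectorial functionals of linear growth is established in [Bi], [MP], [BS1], [BS2] and [BGS]. These works require a quantitative strict convexity for large gradients, which the total variation lacks; see [Gm] for the role of this requirement. Jumps for total variation problems have been estimated without the coarea formula in [V] and [CL], and in one dimension in [GL]. There a strictly convex fidelity term is present, and the jumps of the minimizer are compared with those of a datum. We know of no earlier description of the singularities of vector-valued maps of least gradient.

The Euclidean setting matters for our conclusions. With a weight in the domain, even scalar minimizers can jump when the boundary data are Lipschitz; see [HKL] and [HKLS]. If the total variation is replaced by the sum of the variations of the components, then $(f(x_1),f(x_2))$ is a minimizer for every monotone $f$, and all three results fail.

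The proofs use a degenerate elliptic operator built from the energy–momentum tensor. The Bochner identity for this operator goes back to [U], and the use of $\log|Du|$ goes back to [BDM] and, for systems, to [Bi] and [BS1]. Integration against a Green function is in the spirit of Evans' adjoint method [E]. The new ingredients are Lemma 4.2, which shows that the tangential derivatives of $u$ disappear wherever energy concentrates, and the estimate (6.5), which does the same on the super-level sets of the Green function.

Section 2 fixes the notation. In Section 3 we construct smooth approximations and derive estimates for them. The three main theorems are proved in Sections 4, 5 and 6, and Section 7 gives an application to the Dirichlet problem.

## 2. Notation and background

Throughout, $n\ge2$, $N\ge1$, and $\Omega\subset\mathbb R^n$ is open. Matrices carry the Euclidean (Frobenius) norm and the corresponding inner product $X:Y$. An $N\times n$ matrix $\sigma$ has columns $\sigma_i$ and rows $\sigma^\alpha$. Divergence and curl act on rows, and repeated indices are summed. We write $\|Du\|$ for the variation measure of a BV map and refer to [AFP] for the basic theory. The constant $C$ may change from line to line.

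**Definition 2.1.** A map $u\in BV_{\rm loc}(\Omega;\mathbb R^N)$ is of *least gradient* in $\Omega$ if $\|Du\|(K)\le\|D(u+\phi)\|(K)$ for every $\phi\in BV(\Omega;\mathbb R^N)$ with compact support $K\subset\Omega$.

We call $a$ a *cluster value* of a locally bounded map $u$ at $x$ if $\{|u-a|<r\}\cap B(x,r)$ has positive measure for all $r>0$. Let $u[x]$ be the convex hull of the cluster values. We say that $u$ is *continuous at* $x$ if $u[x]$ is a single point, which is then denoted by $u(x)$. The set of all other points is denoted by $S_u$. The *level sets*
$$\Lambda_c:=\{x\in\Omega:\ c\in u[x]\},\qquad c\in\mathbb R^N,$$
are relatively closed in $\Omega$.

A set $E$ is *of minimal surface* in an open set $V$ if $\chi_E$ is of least gradient there. We write $\partial E$ for the support of $\|D\chi_E\|$ in $V$. The following facts can be found in [Gi]. We have $\|D\chi_E\|=\mathcal H^{n-1}|_{\partial E}$, and
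$$C^{-1}r^{n-1}\le \mathcal H^{n-1}(\partial E\cap B(x,r))\le Cr^{n-1}\quad\text{if }x\in\partial E,\ B(x,r)\subset V. \tag{2.1}$$
The sets of minimal surface form a compact family in $L^1_{\rm loc}(V)$, and along a convergent sequence the boundaries converge locally in the Hausdorff sense. The boundary $\partial E$ is an analytic minimal hypersurface outside a closed set of dimension at most $n-8$.

By an *area minimizing hypersurface in* $V$ we mean a connected, relatively closed set $\Sigma\subset V$ which, in a small ball around each of its points, is the boundary of a set of minimal surface.

We will use the strong maximum principle: if the supports of two stationary integral $(n-1)$-varifolds meet in an $\mathcal H^{n-2}$-null set, then they are disjoint. See [Wi, Theorem 19.1]; the earlier version in [I] is enough for us. Each component of the regular part of $\partial E$ is a stationary varifold. Hence the components of $\partial E$ are locally finite, and the regular part of an area minimizing hypersurface is connected.

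**Definition 2.2.** A relatively closed set $Z\subset V$ is *minimal in the barrier sense* in $V$ if the following holds. Whenever $\psi\in C^2(V)$ and $\psi|_Z$ has a local maximum at $x$, the sum of the $n-1$ smallest eigenvalues of $D^2\psi(x)$ is at most zero.

These are the $(n-1,0)$-sets of White [Wh]. They include the supports of stationary $(n-1)$-varifolds, and the class is closed under local Hausdorff limits. A smooth hypersurface has this property exactly when it is minimal. The choice $\psi=|x|^2$ shows that such a set, if nonempty, is not compact.

Finally, we need the inequality of Meyers and Ziemer [MZ]. If a measure $\vartheta$ satisfies $\vartheta(B(x,r))\le Kr^{n-1}$ for all $x$ in its support and all $r>0$, then
$$\int|\phi|\,d\vartheta\le CK\int|\nabla\phi|\,dx\qquad\text{for all }\phi\in\operatorname{Lip}_c(\mathbb R^n). \tag{2.2}$$

## 3. Approximation of maps of least gradient

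For the rest of the paper $u$ is a map of least gradient in $\Omega$. Minimizers need not be unique, so we have to arrange that the approximations converge to the given one.

**Proposition 3.1.** *Let $U\Subset\Omega$ be open. There are uniformly bounded maps $u_j\in C^\infty(U;\mathbb R^N)$ and numbers $0<\varepsilon_j\le1/j$ with the following properties. Put*
$$v_j:=(\varepsilon_j^2+|Du_j|^2)^{1/2},\qquad \sigma^{(j)}:=Du_j/v_j,\qquad b_j:=\operatorname{div}\sigma^{(j)}.$$
*Then $u_j\to u$ in $L^1(U)$, the functions $v_j$ are bounded in $L^1(U)$, and $v_j\,dx\to\|Du\|$ weakly\* in $U$. Moreover,*
$$|b_j|\le 1/j,\qquad \sigma^{(j)}:Db_j\ge-1/j\qquad\text{in }U, \tag{3.1}$$
*and*
$$u_j(x_j)\to u(x)\quad\text{whenever }x_j\to x\in U\setminus S_u. \tag{3.2}$$

The proof needs the following estimate of De Giorgi type; compare [BS1].

**Lemma 3.2.** *If $B(x,2r)\Subset\Omega$ and $c\in\mathbb R^N$, then*
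$$\operatorname*{ess\,sup}_{B(x,r)}|u-c|\le Cr^{-n}\int_{B(x,2r)}|u-c|\,dy .$$
*In particular, $u$ is continuous at $x$ if $r^{1-n}\|Du\|(B(x,r))\to0$ as $r\to0$.*

*Proof.* We may take $x=0$, $c=0$ and $r=1$. Let $P_k$ be the nearest point projection onto the closed ball of radius $k$ in $\mathbb R^N$, and let $w_k:=(|u|-k)_+$. For $0<k<l$,
$$\|DP_ku\|+(1-k/l)\|Dw_l\|\le\|Du\|.$$
This holds pointwise for smooth maps, and in general by mollification. Let $\eta$ be a cutoff function. Comparing $u$ with $(1-\eta)u+\eta P_ku$ gives
$$(1-k/l)\int\eta\,d\|Dw_l\|\le\int|\nabla\eta|\,w_k\,dy. \tag{3.3}$$
Put $k_i:=d(2-2^{-i})$ and $Y_i:=d^{-1}\int_{B(0,1+2^{-i})}w_{k_i}$. By (3.3) and the Sobolev and Chebyshev inequalities, $Y_{i+1}\le C8^iY_i^{1+1/n}$. Thus $Y_i\to0$ if $d>C\int_{B(0,2)}|u|$, and then $|u|\le2d$ in $B(0,1)$. The last assertion follows from the Poincaré inequality. ∎

*Proof of Proposition 3.1.* Multiplying $u$ by a cutoff function, we obtain a BV map $\bar u$ on a large flat torus $\mathbb T$, with $\bar u=u$ near $\overline U$ and $|\bar u|\le M$. Let $\rho:\mathbb T\to[0,1]$ be smooth with zero set $\overline U$. Choose smooth maps $\phi_\ell$ with $|\phi_\ell|\le M$ and $\|\phi_\ell-\bar u\|_{L^2}\le1/\ell$. Fix $j$, take $\beta\in(0,1]$ with $\beta(2M+\|D\phi_j\|_\infty)\le1/j$, and consider
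$$I_\ell(w):=\int_{\mathbb T}\sqrt{\ell^{-2}+|Dw|^2}+\frac\beta2|w-\phi_j|^2+\frac\ell2\rho\,|w-\phi_\ell|^2\,dx .$$

We first find a smooth minimizer. Put
$$a:=\beta+\ell\rho,\qquad \varphi:=\beta\phi_j+\ell\rho\phi_\ell,\qquad K:=\beta^{-1}(M\|\nabla a\|_\infty+\|D\varphi\|_\infty).$$
Replace $\sqrt{\ell^{-2}+t^2}$ by a smooth function $\Psi(t)$ that agrees with it for $t\le K+1$ and has $\Psi''$ between two positive constants. The modified functional has a minimizer $w\in W^{1,2}$, and $|w|\le M$ by truncation. It solves
$$\operatorname{div}\big(\Psi'(|Dw|)Dw/|Dw|\big)=aw-\varphi,$$
so it is smooth by [U], [T] and Schauder theory. Differentiating in $x_k$ and multiplying by $\partial_kw$, we get
$$\operatorname{div}\big(\mathcal B\,\nabla|Dw|^2\big)\ge\beta|Dw|\,(|Dw|-K)$$
with a positive definite matrix field $\mathcal B$. Evaluating at a maximum point of $|Dw|$ shows that $|Dw|\le K$. Thus $w=:w_\ell$ solves the Euler–Lagrange system of $I_\ell$, and by convexity it minimizes $I_\ell$.

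Comparison with mollifications of $\bar u$ gives
$$I_\ell(w_\ell)\le\|D\bar u\|(\mathbb T)+\tfrac\beta2\|\bar u-\phi_j\|_{L^2}^2+C/\ell .$$
Hence a subsequence of $w_\ell$ converges in $L^2$ to a BV map $w$ that equals $\bar u$ outside $\overline U$. Since $u$ is of least gradient, $\|Dw\|(\mathbb T)\ge\|D\bar u\|(\mathbb T)$. By lower semicontinuity, $\|w-\phi_j\|_{L^2}\le1/j$.

We take $u_j:=w_\ell$ and $\varepsilon_j:=1/\ell$ for a large $\ell$ in this subsequence. Then $u_j\to\bar u$ in $L^2$ and $\limsup_j\int_{\mathbb T}v_j\le\|D\bar u\|(\mathbb T)$, which implies the weak\* convergence. In $U$ we have $b_j=\beta(u_j-\phi_j)$, and (3.1) follows.

To prove (3.2), test the equation with $\eta(u_j-c-P_k(u_j-c))$ and use $|Du_j|^2/v_j\ge|Du_j|-\varepsilon_j$. This gives (3.3) for $u_j-c$, with the additional term $j^{-1}\int\eta\,(w_k+\chi_{\{w_l>0\}})$ on the right. For fixed $d$ and large $j$ this term does not affect the iteration. Therefore
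$$\limsup_{j\to\infty}\sup_{B(x,r)}|u_j-c|\le Cr^{-n}\int_{B(x,2r)}|u-c|\,dy,$$
and (3.2) follows on taking $c=u(x)$ and letting $r\to0$. ∎

We now fix $U$ and the sequence $u_j$, passing to subsequences when needed. We may assume that $\sigma^{(j)}\to\mathbf z$ weakly\* in $L^\infty(U)$. Then $|\mathbf z|\le1$ and $\operatorname{div}\mathbf z=0$. For $V\subset U$ open and $w\in BV_{\rm loc}(V;\mathbb R^N)$, define
$$\mathcal D_w(\eta):=\int\eta\,d\|Dw\|+\int w\cdot\mathbf z\nabla\eta\,dx,\qquad\eta\in C_c^\infty(V).$$
Where $w$ is Lipschitz, $\mathcal D_w$ has density $|Dw|-\mathbf z:Dw$. By mollification, $\mathcal D_w$ is always a nonnegative measure.

We call $w$ *calibrated* if $\mathcal D_w=0$. Taking $\eta=1$ near the support of a perturbation shows that calibrated maps are of least gradient. By lower semicontinuity, $L^1_{\rm loc}$-limits of calibrated maps are calibrated. Testing the equation for $u_j$ with $\eta u_j$ shows that $u$ is calibrated.

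In computations we omit the index $j$ from quantities derived from $u_j$, write $\delta=1/j$, and assume that $j$ is large. Constants never depend on $j$. Put
$$d\mu:=v\,dx,\qquad h:=\log v,\qquad\zeta:=v^{-1/2},\qquad A:=I-\sigma^T\sigma,\qquad|X|_A^2:=X\cdot AX,$$
$$Lf:=v^{-1}\operatorname{div}(vA\nabla f),\qquad \mathcal E(f):=\int|\nabla f|_A^2\,d\mu .$$
Let $s_1\ge s_2\ge\cdots$ be the singular values of $\sigma$, and define
$$q:=(1-s_1^2)^{1/2},\qquad\kappa^2:=\sum_\alpha|\nabla u_j^\alpha|_A^2,\qquad Q:=|D\sigma|^2+(1-|\sigma|^2)|\nabla h|^2 .$$
Note that $q^2I\le A\le I$ and $\operatorname{tr}A\ge n-1$. The quantity $\kappa$ measures the derivatives of $u_j$ orthogonal to its direction of fastest change.

**Lemma 3.3.** *We have*
$$Lf=A:D^2f-b\cdot\sigma\nabla f, \tag{3.4}$$
$$Lh\ge Q-\delta,\qquad|\nabla h|_A^2\le2Q,\qquad L\zeta\le\delta\zeta/2, \tag{3.5}$$
$$\kappa\le\sqrt2\,vq,\qquad\kappa|X|\le\sqrt2\,v|X|_A,\qquad|\nabla\kappa|\le Cv\sqrt Q . \tag{3.6}$$

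*Proof.* Since $\partial_kv=\sigma:\partial_kDu_j$, the $k$-th component of $\operatorname{div}(vA)$ is $-\partial_ku_j\cdot b$. This gives (3.4).

Next,
$$\partial_i\partial_ku_j=v(\partial_k\sigma_i+\sigma_i\partial_kh),\qquad\sigma:\partial_k\sigma=(1-|\sigma|^2)\partial_kh. \tag{3.7}$$
It follows that $\partial_ku_j\cdot\partial_k\sigma_i=v(A\nabla h)_i$. Taking the divergence and using (3.7) again, we obtain $Lh=Q+\sigma:Db$.

Lagrange's identity gives
$$|X|_A^2=\sum_\alpha|X\wedge\sigma^\alpha|^2+(1-|\sigma|^2)|X|^2. \tag{3.8}$$
By (3.7), $\sigma_k\partial_ih-\sigma_i\partial_kh=\partial_k\sigma_i-\partial_i\sigma_k$. Hence $\sum_\alpha|\nabla h\wedge\sigma^\alpha|^2\le2|D\sigma|^2$, and so $|\nabla h|_A^2\le2Q$. Since $L\zeta=\zeta(\frac14|\nabla h|_A^2-\frac12Lh)$, this proves (3.5).

Because $\sum_{i\ge2}s_i^2\le q^2$, we have $\kappa^2=v^2\sum_is_i^2(1-s_i^2)\le2v^2q^2$. This gives the first two inequalities in (3.6). By (3.8), $\kappa$ is the length of the vector with components $v\,\sigma^\alpha\wedge\sigma^\beta$ and $\varepsilon\sigma$. Therefore $|\nabla\kappa|\le\kappa|\nabla h|+Cv|D\sigma|\le Cv\sqrt Q$. ∎

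**Lemma 3.4.** *For every $\phi\in\operatorname{Lip}_c(U)$,*
$$\int|\phi|\,d\mu\le C\int|\nabla\phi|\,dx, \tag{3.9}$$
$$\int|\nabla(\kappa^2\phi^2)|\,dx\le C\,\|\kappa\phi\|_{L^2(\mu)}\,\mathcal E(\phi)^{1/2}, \tag{3.10}$$
$$\int(1+Q+\kappa^2)\,\phi^2\,d\mu\le C\,\mathcal E(\phi). \tag{3.11}$$
*In particular, $\int_K(1+Q+\kappa^2)\,d\mu$ is bounded in $j$ for each compact $K\subset U$.*

*Proof.* For (3.9), use $v\le\sigma:Du_j+\varepsilon$, integrate by parts, and recall that $u_j$, $\sigma$ and $b$ are bounded.

By (3.4), $L|x|^2\ge1$ in $U$. Multiplying by $\phi^2$ and integrating by parts gives $\int\phi^2d\mu\le C\mathcal E(\phi)$. In the same way, (3.5) gives
$$\int(Q-\delta)\phi^2d\mu\le2\int|\phi|\,|\nabla\phi|_A|\nabla h|_A\,d\mu\le\frac12\int Q\phi^2d\mu+4\mathcal E(\phi).$$
This proves (3.11) apart from the term $\kappa^2$. By (3.6),
$$|\nabla(\kappa^2\phi^2)|\le Cv\,\kappa|\phi|\,\big(|\phi|\sqrt Q+|\nabla\phi|_A\big),$$
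so (3.10) follows from the Cauchy–Schwarz inequality. Applying (3.9) to $\kappa^2\phi^2$ and then (3.10) bounds the remaining term of (3.11). ∎

## 4. Structure of the singular part

The following theorem takes the place of the coarea formula.

**Theorem 4.1.** *Let $u$ be of least gradient in $\Omega$, and let $B\Subset\Omega$ be a ball. There are a continuous map $u_0\in W^{1,1}(B;\mathbb R^N)$ of least gradient, a $\sigma$-finite measure $\Pi$, and measurable families of unit vectors $e_\omega\in\mathbb R^N$ and sets $E_\omega$ of minimal surface in $B$, such that*
$$Du=Du_0+\int e_\omega\otimes D\chi_{E_\omega}\,d\Pi(\omega),\qquad\|Du\|=\|Du_0\|+\int\|D\chi_{E_\omega}\|\,d\Pi(\omega). \tag{4.1}$$
*Any two components of the boundaries $\partial E_\omega$ are either equal or disjoint.*

We take $U\Supset B$ and first isolate the part of the energy that concentrates. Along a subsequence, the limit $\lim_j\int_{\{h_j\le k\}}v_j\,dx$ exists for every $k\in\mathbb N$. Let $k_j\to\infty$ so slowly that $\int_{\{h_j\le k_j\}}v_j\,dx$ tends to the supremum of these limits. Then the functions $v_j\chi_{\{h_j\le k_j\}}$ are equi-integrable.

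Fix a smooth function $\xi:\mathbb R\to[0,1]$ with $\xi=0$ on $(-\infty,1/2]$ and $\xi=1$ on $[1,\infty)$, and set $F:=\xi(h/k_j)$. Then
$$(1-F)v\ \text{ is equi-integrable},\qquad|\nabla F|_A\le C\sqrt Q/k_j,\qquad v\ge e^{k_j/2}\text{ on }\{F>0\}. \tag{4.2}$$
The proof of the theorem rests on two lemmas.

**Lemma 4.2.** *Let $P:=\sigma\sigma^T$. For every nonnegative $\eta\in C_c^\infty(U)$,*
$$\int\eta F\,\big(vq+|\nabla P|_A\big)\,d\mu\to0\qquad\text{as }j\to\infty.$$

*Proof.* Put $\tau:=v\sigma A$, $\theta:=(1+|\tau|^2)^{-1/2}$ and $\Gamma:=\theta\tau$. The singular values of $\tau$ are $vs_i(1-s_i^2)$, and $s_i^2\le1/2$ for $i\ge2$. Since $v^2q^2=\varepsilon^2+v^2\sum_{i\ge2}s_i^2$, we have
$$|\tau|\le\kappa,\qquad v^2q^2\le\varepsilon^2+4|\tau|^2,\qquad\theta vq\le2. \tag{4.3}$$

*Step 1: pointwise estimates.* At a given point, let $e\in\mathbb R^N$ and $\nu\in\mathbb R^n$ be unit singular vectors of $\sigma$ for $s_1$. For an $N\times n$ matrix $X$ write
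$$X^\perp:=(I-e\otimes e)\,X\,(I-\nu\otimes\nu).$$
This orthogonal projection is used only at the given point and is never differentiated. We have
$$\sigma=e\otimes\nu+O(q),\qquad\tau=v\sigma^\perp+O(vq^2).$$
By (3.5) and (3.7),
$$q|\nabla h|+|(I-\nu\otimes\nu)\nabla h|\le C\sqrt Q,\qquad e\cdot(\partial_i\sigma)\nu=O(q\sqrt Q). \tag{4.4}$$

The differential of $\sigma\mapsto\sigma-\sigma\sigma^T\sigma$ at $e\otimes\nu$ is $X\mapsto X^\perp-2(e\cdot X\nu)\,e\otimes\nu$. Consequently
$$\partial_i\tau=\tau\,\partial_ih+v(\partial_i\sigma)^\perp+O(vq\sqrt Q)=(\partial_iDu_j)^\perp+O(vq\sqrt Q).$$
Let $W_i:=D\sigma_i$ be the matrix with columns $\partial_k\sigma_i$. By (3.7), $\partial_iDu_j=vW_i+v\sigma_i\otimes\nabla h$. By (4.4), $(\sigma_i\otimes\nabla h)^\perp=O(q\sqrt Q)$. Hence
$$\partial_i\tau=vW_i^\perp+O(vq\sqrt Q). \tag{4.5}$$
In particular $|\nabla\tau|\le Cv\sqrt Q$.

Now $\partial_i\Gamma=\theta\big(\partial_i\tau-(\Gamma:\partial_i\tau)\Gamma\big)$. Thus $\partial_i\tau:\partial_i\Gamma\ge|\nabla\Gamma|^2$ and $|\nabla\Gamma|\le C\theta v\sqrt Q$. By (4.5) and (4.3),
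$$|\partial_i\Gamma-(\partial_i\Gamma)^\perp|\le C(\theta vq+\theta^2v^2q^2)\sqrt Q\le C\sqrt Q .$$
Using (4.5) once more, we obtain
$$W_i:\partial_i\Gamma\ge W_i^\perp:\partial_i\Gamma-CQ\ge v^{-1}|\nabla\Gamma|^2-CQ. \tag{4.6}$$

For a unit vector $X\in\mathbb R^n$ we have $|\partial_XP|\le2|(\partial_X\sigma)\nu|+Cq\sqrt Q$. If $X\perp\nu$, then (4.4) gives $(\partial_X\sigma)\nu=\nu_iW_i^\perp X+O(q\sqrt Q)$. The derivative in the direction $\nu$ enters $|\nabla P|_A$ with the factor $q$. Therefore, by (4.5),
$$|\nabla P|_A\le C\big(v^{-1}|\nabla\tau|+q\sqrt Q\big)\le C\big(v^{-1}|\nabla\Gamma|+(|\Gamma|+q)\sqrt Q\big). \tag{4.7}$$
For the last inequality, consider separately the cases $|\tau|\le1$ and $|\tau|>1$.

*Step 2: integration.* Let $\psi:=\eta F$. From $|\Gamma|\le\min\{1,\kappa\}$, (3.6) and (4.2),
$$|\Gamma|\,|\nabla\psi|\le Cv(1+\sqrt Q)/k_j. \tag{4.8}$$
Two integrations by parts give
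$$\int W_i:\partial_i(\psi\Gamma)\,dx=\int b\cdot\operatorname{div}(\psi\Gamma)\,dx.$$
By Lemma 3.4 the right side is $O(\delta)$, and $\int\psi Q\,dx\le Ce^{-k_j/2}$. So (4.6) and (4.8) yield
$$\int\psi\,v^{-1}|\nabla\Gamma|^2dx\le C(\delta+1/k_j).$$
By the Cauchy–Schwarz inequality, $\int\psi|\nabla\Gamma|\,dx\to0$. Applying (3.9) to $\psi|\Gamma|$ and using (4.8), we get $\int\psi|\Gamma|\,d\mu\to0$.

By (4.3), $vq\le\varepsilon+2|\Gamma|(1+\kappa)$. Since $|\Gamma|\le1$ and $\kappa$ is locally bounded in $L^2(\mu)$, it follows that $\int\psi\,vq\,d\mu\to0$. In particular $\int\psi q\,d\mu\to0$. The assertion about $P$ now follows from (4.7) and the Cauchy–Schwarz inequality. ∎

We call an area minimizing hypersurface $\Sigma$ in $B$ a *leaf* if, near each of its points, $\Sigma=\partial E$ with $e\chi_E$ calibrated for some unit vector $e$. At a regular point we attach to it the matrix $e\otimes\nu$, where $\nu$ is the inner normal of $E$.

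**Lemma 4.3.** *Two leaves that meet are equal, and they carry the same matrices $e\otimes\nu$.*

*Proof.* Near a regular point $p$ of a leaf $\Sigma$, choose coordinates in which $E=\{x_n>f(x')\}$. Let $E_t:=\{x_n>f+t\varphi\}$, where $\varphi$ is a cutoff function equal to $1$ near $p'$. Since the graph is minimal, the perimeter of $E_t$ exceeds that of $E$ by at most $Ct^2$. Hence $\mathcal D_{e\chi_{E_t}}$ has mass at most $Ct^2$.

By convexity, the average $w:=\frac1{2s}\int_{-s}^se\chi_{E_t}\,dt$ has $\mathcal D_w$ of mass at most $Cs^2$. In a fixed neighborhood $V$ of $p$ the map $w$ is Lipschitz. On $\{|x_n-f|<s\}\cap V$ it satisfies $Dw=|Dw|\,e\otimes\nu(x')$ and $|Dw|\ge1/(2s)$. Since $|\mathbf z|\le1$, we conclude that
$$\int_{V\cap\{|x_n-f|<s\}}|\mathbf z-e\otimes\nu|^2\,dx\le Cs^3 .$$

Suppose that $p$ is also a regular point of a leaf $\Sigma'$, and that the two leaves are transversal at $p$ or coincide near $p$. In any neighborhood of $p$, their slabs of width $s$ then overlap in a set of volume at least $s^2/C$. Letting $s\to0$, we find that the two matrices agree at $p$. In particular, transversal intersections do not occur.

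At a point of tangency, the difference of the two graph functions solves a linear elliptic equation. Unless it vanishes identically, Hopf's lemma provides a zero with nonzero gradient, that is, a transversal intersection. Thus the leaves coincide near every common regular point.

The set $\operatorname{reg}\Sigma\setminus\operatorname{sing}\Sigma'$ is connected and dense in $\Sigma$, and likewise with the roles exchanged. So one common regular point forces $\Sigma=\Sigma'$. If there is none, the strong maximum principle shows that the leaves are disjoint. ∎

*Proof of Theorem 4.1.* The pairs $(u_j,P)$ take values in a fixed compact set $Y$, whose points we write as $y=(a_y,P_y)$. Push the measures $Fv\,dx$ and $F\,Du_j\,dx$ forward by $x\mapsto(x,u_j(x),P(x))$. Let $\lambda$ and $\vec\lambda$ be their weak\* limits on $U\times Y$ along a subsequence. Disintegrating with respect to the marginal $\pi$ of $\lambda$ on $Y$, we obtain measures $\lambda_y$ and $\vec\lambda_y$ on $U$, with $|\vec\lambda_y|\le\lambda_y$.

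Let $v_0$ and $G_0$ be weak $L^1$-limits of $(1-F)v$ and $(1-F)Du_j$. Then $|G_0|\le v_0$, and
$$Du=G_0\,dx+\int\vec\lambda_y\,d\pi,\qquad\|Du\|=v_0\,dx+\int\lambda_y\,d\pi .$$
The triangle inequality forces $|G_0|=v_0$, and $|\vec\lambda_y|=\lambda_y$ for a.e. $y$.

Let $\Phi$ be smooth and put $\varphi:=F\,\Phi(u_j,P)$. By (3.8),
$$|\operatorname{curl}(\varphi\,Du_j)|\le Cv|\nabla\varphi|_A\le Cv\big(F\kappa+F|\nabla P|_A+\sqrt Q/k_j\big).$$
By Lemma 4.2 this tends to zero in $L^1_{\rm loc}(U)$. Thus $\int\Phi(y)\vec\lambda_y\,d\pi$ is curl free for every $\Phi$. Consequently, for a.e. $y$ we have $\vec\lambda_y=Dw_y$ in $B$, where $w_y\in BV(B;\mathbb R^N)$ has mean zero.

The distance from $P$ to the set of rank one orthogonal projections is at most $Cq$, and $|Du_j-PDu_j|\le Cvq$. By Lemma 4.2, for a.e. $y$ there is therefore a unit vector $e_y$ with $P_y=e_y\otimes e_y$ and $P_y\vec\lambda_y=\vec\lambda_y$. This means that $w_y=\phi_ye_y$ with $\phi_y$ *real-valued*, so the coarea formula applies to it. Set
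$$\omega:=(y,t),\quad d\Pi:=d\pi\,dt,\quad E_\omega:=\{\phi_y>t\},\quad e_\omega:=e_y,\quad a_\omega:=a_y,\quad u_0:=u-\int w_y\,d\pi .$$
Then $Du_0=G_0\,dx$, and (4.1) holds. It follows that
$$0=\mathcal D_u=\mathcal D_{u_0}+\int\mathcal D_{e_\omega\chi_{E_\omega}}d\Pi .$$
After discarding a null set of indices, $u_0$ and all the maps $e_\omega\chi_{E_\omega}$ are calibrated. The components of $\partial E_\omega$ are thus leaves, and Lemma 4.3 applies to them.

It remains to prove that $u_0$ is continuous. For $K\in\mathbb N$ put $H:=(1-\sqrt K\zeta)_+$, and let $\rho_K$ be a weak $L^1$-limit of $(1-F)Hv$. Since $v\le4K+2Hv$, we have $v_0\le4K+2\rho_K$. By equi-integrability, $\|\rho_K\|_{L^1}\to0$ as $K\to\infty$.

By (3.5), $LH\ge-\delta$ in the weak sense. By (4.2), $\int F\,Lf\,d\mu\to0$ for $f\in C_c^2(U)$, and $F(1-H)\to0$ uniformly. Writing $(1-F)H=H-F+F(1-H)$, we obtain
$$\liminf_{j\to\infty}\int(1-F)H\,A:D^2f\,d\mu\ge0\qquad\text{for }0\le f\in C_c^2(U).$$

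We now argue as in the mean value inequality of [MS]. Let $B(x_0,R)\subset B$. Let $\gamma\ge0$ be smooth, nonincreasing, constant near $0$, and supported in $[0,1)$. For $r\le R$ take the compactly supported $f$ with $\nabla f=-\gamma(t)(x-x_0)$, where $t=|x-x_0|/r$. Then $A:D^2f\le-(n-1)\gamma(t)-t\gamma'(t)$, and hence
$$\frac d{dr}\Big(r^{1-n}\int\gamma(t)\rho_K\,dx\Big)=-r^{-n}\int\big((n-1)\gamma(t)+t\gamma'(t)\big)\rho_K\,dx\ge0 .$$
Letting $\gamma$ increase to $\chi_{[0,1)}$, we get
$$r^{1-n}\|Du_0\|(B(x_0,r))\le CKr+2R^{1-n}\|\rho_K\|_{L^1}.$$
Let $r\to0$ and then $K\to\infty$. By Lemma 3.2, $u_0$ is continuous at $x_0$. ∎

## 5. Continuity and the jump set

**Theorem 5.1.** *Let $u$ be of least gradient in $\Omega$. Then $S_u$ is the union of at most countably many pairwise disjoint area minimizing hypersurfaces $\Sigma_i$ in $\Omega$. For each $i$ there are vectors $a_i^+\ne a_i^-$ with the following property. Near any $x\in\Sigma_i$ we can write $\Sigma_i=\partial E$ in such a way that $u$ has the essential limit $a_i^+$ at $x$ from within $E$, and the essential limit $a_i^-$ from outside $E$.*

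*Proof.* Consider the decomposition (4.1) in a ball $B$. For $x\in B$ let
$$I_x:=\{\omega:x\in\partial E_\omega\},\qquad m:=\Pi(I_x).$$
By the lower bound in (2.1), the indices for which $\partial E_\omega$ meets a given compact subset of $B$ form a set of finite $\Pi$-measure. We showed above that $\|Du_0\|$ has $(n-1)$-density zero everywhere. If $m=0$, then the upper bound in (2.1) and dominated convergence give $r^{1-n}\|Du\|(B(x,r))\to0$. Thus $u$ is continuous at $x$.

Suppose that $m>0$, and let $\Sigma$ be the leaf through $x$. By Lemma 4.3, $\Sigma$ is a component of $\partial E_\omega$ for $\omega\in I_x$, and it is disjoint from $\partial E_\omega$ for all other $\omega$. Let $(e,E)$ be one of the pairs $(e_\omega,E_\omega)$ with $\omega\in I_x$. In a neighborhood of $\Sigma$ that meets no other component of $\partial E$, put
$$\tilde u:=u-me\chi_E.$$
By Lemma 4.3 and (4.1), $\|D\tilde u\|=\|Du\|-m\mathcal H^{n-1}|_\Sigma$, and so $\tilde u$ is calibrated. Each set $\partial E_\omega\setminus\Sigma$ is closed in $B$. The preceding density argument therefore shows that $\tilde u$ is continuous at every point of $\Sigma$.

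Next we show that $\tilde u$ is constant on $\Sigma$. Let $p\in\mathbb R^N$, and pass to the limit in $\nabla(p\cdot u_j)^2=2(p\cdot u_j)\nabla(p\cdot u_j)$. Up to an absolutely continuous measure,
$$D(p\cdot u)^2=2\int(p\cdot a_\omega)(p\cdot e_\omega)\,D\chi_{E_\omega}\,d\Pi .$$
Let $\bar a:=m^{-1}\int_{I_x}a_\omega\,d\Pi$. Restricting both sides to $\Sigma$ gives
$$\big(p\cdot(\tilde u+me)\big)^2-(p\cdot\tilde u)^2=2m\,(p\cdot\bar a)(p\cdot e)\qquad\mathcal H^{n-1}\text{-a.e. on }\Sigma .$$
Let $p$ run through a basis of vectors with $p\cdot e\ne0$. We find that $\tilde u=\bar a-me/2$ a.e. on $\Sigma$, and by continuity everywhere on $\Sigma$.

Thus $S_u\cap B$ is a disjoint union of leaves, and at each point of such a leaf the cluster values of $u$ are the two vectors $\bar a\pm me/2$. Since $\|Du\|\ge m\mathcal H^{n-1}|_\Sigma$, the leaves with $m\ge1/k$ form a locally finite family for each $k$.

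Hence only countably many pairs of cluster values occur in $\Omega$. The set of points with a given pair is relatively closed in $\Omega$, and in every ball $B\Subset\Omega$ it is a locally finite disjoint union of area minimizing hypersurfaces. The components of these sets are the required $\Sigma_i$. ∎

We also need to know that $u$ is constant on the leaves that carry no jump. Let $S\subset U$ be the support of the concentration measure $\int\lambda_y\,d\pi$.

**Lemma 5.2.** *Let $B\Subset U$ be a ball. Through every $x\in S\cap B$ there passes a leaf $\Sigma\subset S$ in $B$ on which $u[\,\cdot\,]$ is constant.*

*Proof.* Let $\mathcal S\subset U\times\mathbb R^N$ be the support of the image of $\lambda$ under $(x,y)\mapsto(x,a_y)$. Its projection to $U$ is $S$. For a.e. $\omega$ we have $\partial E_\omega\times\{a_\omega\}\subset\mathcal S$, and the union of these sets is dense in $\mathcal S\cap(B\times\mathbb R^N)$.

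Choose $a$ with $(x,a)\in\mathcal S$. By the compactness of sets of minimal surface, there is a calibrated map $e\chi_E$ with $x\in\partial E$ and $\partial E\times\{a\}\subset\mathcal S$. Let $\Sigma$ be the component of $\partial E$ containing $x$.

If $\Sigma$ meets $S_u$, then by Lemma 4.3 it is one of the leaves found in the proof of Theorem 5.1, and the claim follows. Otherwise (3.2) shows that $u=a$ on $\Sigma$. ∎

## 6. Lipschitz regularity

**Theorem 6.1.** *Let $u$ be of least gradient in $\Omega$. Suppose that $u$ is not Lipschitz in any neighborhood of $x_0\in\Omega$, and let $c\in u[x_0]$. Then there is a set $Z$, minimal in the barrier sense in $\Omega$, with $x_0\in Z\subset\Lambda_c$. Moreover,*
$$\liminf_{r\to0}r^{1-n}\,\mathcal H^{n-1}(\Lambda_c\cap B(x_0,r))\ge1/C(n). \tag{6.1}$$

The gradients $Du_j$ may blow up on sets that carry no energy in the limit, and Section 4 says nothing about such sets. We detect them by weighting $\mu$ with a Green function. Define the relatively closed set
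$$Z_U:=\Big\{x\in U:\ \limsup_{j\to\infty}\sup_{B(x,r)\cap U}v_j=\infty\ \text{ for all }r>0\Big\}.$$
It contains $S$, and $u$ is locally Lipschitz in $U\setminus Z_U$. In $U\setminus S$ the map $u$ is continuous by Theorem 4.1, and $u_j\to u$ locally uniformly there by (3.2).

**Proposition 6.2.** *Let $x_0\in Z_U$ and $0<R\le1$, with $B(x_0,4R)\Subset U\setminus S$. Put $c:=u(x_0)$ and $B:=B(x_0,R)$. There are a finite measure $\vartheta$ on $B$, concentrated on $Z_U\cap\Lambda_c$, and a field of symmetric matrices with $0\le\bar A\le I$ and $\operatorname{tr}\bar A\ge n-1$, such that*
$$f(x_0)=-\int\bar A:D^2f\,d\vartheta\qquad\text{for all }f\in C_c^2(B). \tag{6.2}$$
*Furthermore, $\vartheta(B(y,r))\le C(n)R^{3-n}r^{n-1}$ for all $y\in B\setminus B(x_0,R/2)$ and $r>0$.*

*Proof.* Along a subsequence there are points $x_j\to x_0$ with $t_j:=\zeta(x_j)^{1/2}\to0$. Choose open sets $D_j$ with smooth boundary such that
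$$\{\zeta\le t_j\}\cap\overline B\subset D_j\subset\{\zeta<2t_j\}\cap B(x_0,2R).$$
Then $x_j\in D_j$, and $h\ge l_j:=-2\log(2t_j)$ on $D_j$, where $l_j\to\infty$.

Since $B(x_0,4R)$ does not meet $S$, the functions $v_j$ are equi-integrable on $B(x_0,3R)$. Apply (3.11) to the product of $\xi(h/l_j)$ and a cutoff function. This gives
$$\int_{D_j}\kappa^2\,d\mu\le C\mu\big(\{h>l_j/2\}\cap B(x_0,3R)\big)+Cl_j^{-2}\to0. \tag{6.3}$$

*Step 1: the Green function.* For fixed $j$, the operator $-\operatorname{div}(vA\nabla\,\cdot\,)$ is smooth and uniformly elliptic on $\overline{D_j}$. Let $g$ be its Dirichlet Green function with pole $x_j$, extended by zero outside $D_j$. Let $p_j$ be the corresponding harmonic measure, a probability measure on $\partial D_j$. For $f\in C^2(\overline{D_j})$ and $t>0$,
$$f(x_j)+\int g\,Lf\,d\mu=\int f\,dp_j,\qquad\int_{\{g<t\}}|\nabla g|_A^2\,d\mu=t. \tag{6.4}$$
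The choice $f=|x-x_0|^2$ gives $\int g\,d\mu\le4R^2$. On $\partial D_j\cap B$ we have $\zeta\ge t_j$. So the choice $f=\zeta/t_j$ and (3.5) give
$$p_j(B)\le t_j+4R^2\delta\to0 .$$

*Step 2: growth of $g\,d\mu$.* Let $y\in B(x_0,2R)$ and $r>0$, and write $\rho=|x-y|$. Let $f$ be the radial function with
$$\nabla f=\gamma(\rho)(x-y),\qquad\gamma(\rho):=e^\rho(r^2+\rho^2)^{(1-n)/2}.$$
With $a:=|x-y|_A^2/\rho^2\in[0,1]$, formula (3.4) gives
$$\frac{Lf}\gamma\ge n-1+a\Big(\rho-\frac{(n-1)\rho^2}{r^2+\rho^2}\Big)-\delta\rho\ge\frac{r^2}{2(r^2+\rho^2)}\qquad\text{in }D_j.$$
It suffices to check the last inequality for $a=0$ and $a=1$. Thus $Lf\ge0$ in $D_j$, and $Lf\ge r^{1-n}/C(n)$ in $D_j\cap B(y,r)$. By (6.4),
$$\int_{B(y,r)}g\,d\mu\le C(n)\,r^{n-1}\int_{|y-x_j|}^{4R}\rho^{2-n}\,d\rho .$$
Hence, outside any fixed neighborhood of $x_0$, the measures $g\,d\mu$ satisfy (2.2) with a constant independent of $j$.

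*Step 3: $\kappa$ is small where $g$ is large.* Fix a smooth function $0\le\eta\le1$ that vanishes near $x_0$. For $t>0$ put
$$\phi_t:=\eta\min\{(2g/t-1)_+,1\}\in\operatorname{Lip}_c(D_j).$$
By (6.4) and $\mu(\{g\ge t/2\})\le C/t$, we have $\mathcal E(\phi_t)\le C/t$. Step 2 and (3.10) now give
$$\frac t2\,\|\kappa\phi_t\|_{L^2(\mu)}^2\le\int\kappa^2\phi_t^2\,g\,d\mu\le C\int|\nabla(\kappa^2\phi_t^2)|\,dx\le Ct^{-1/2}\|\kappa\phi_t\|_{L^2(\mu)} .$$
Therefore
$$\int_{\{g\ge t\}}\eta^2\kappa^2\,d\mu\le Ct^{-3}\qquad\text{for all }t>0. \tag{6.5}$$

Let $G:=|\nabla g|_A+g$, so that $\int_{\{g<t\}}G^2d\mu\le Ct$. Split $D_j$ into $\{g<t\}$ and the sets $\{2^it\le g<2^{i+1}t\}$, $i\ge0$. By the Cauchy–Schwarz inequality on each piece,
$$\int\eta\,\kappa\,G\,d\mu\le Ct^{1/2}\Big(\int_{D_j}\kappa^2d\mu\Big)^{1/2}+C\sum_{i\ge0}(2^it)^{-1}.$$
Letting $j\to\infty$, using (6.3), and then letting $t\to\infty$, we obtain
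$$\int\eta\,\kappa\,G\,d\mu\to0. \tag{6.6}$$

*Step 4: the measures $g\,d\mu$ concentrate on $\Lambda_c$.* Let $\Phi\ge0$ be smooth on $\mathbb R^N$ and vanish near $c$, and put $\varphi:=\Phi(u_j)$. For large $j$, $\varphi$ vanishes in a fixed neighborhood of $x_0$. So $|\nabla\varphi|_A\le C\eta\kappa$ for a suitable $\eta$ as in Step 3.

The function $\psi:=|x-x_0|^2-4R^2$ satisfies $\psi\le0$ and $L\psi\ge1$ on $\overline{D_j}$. We use (6.4) with $f=\psi\varphi$ and integrate the term $g\psi L\varphi$ by parts. This gives
$$0\ge\int g\,L(\psi\varphi)\,d\mu=\int\big(g\varphi\,L\psi+g\,A\nabla\psi\cdot\nabla\varphi-\psi\,A\nabla g\cdot\nabla\varphi\big)\,d\mu .$$
By (6.6),
$$\int\Phi(u_j)\,g\,d\mu\le C\int\eta\,\kappa\,G\,d\mu\to0 .$$

Finally, let $\vartheta$ and $\bar A\vartheta$ be weak\* limits in $B$ of $g\,d\mu$ and $gA\,d\mu$. The measure $\vartheta$ is concentrated on $\Lambda_c$ by Step 4, and on $Z_U$ because $h\ge l_j$ on $D_j$. Formula (6.2) follows from (6.4), (3.4) and $p_j(B)\to0$. The growth bound follows from Step 2. ∎

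*Proof of Theorem 6.1.* Take $U\Subset\Omega$ containing $x_0$, and put $Z':=Z_U\cap\Lambda_c$. Then $x_0\in Z'$. We show that the condition of Definition 2.2 and the bound (6.1) hold at every $x\in Z'$.

If $x\in S$, Lemma 5.2 gives a leaf through $x$ contained in $Z'$, and both claims follow from the corresponding properties of the leaf.

Let $x\notin S$. Suppose that $\psi|_{Z'}$ has a local maximum at $x$, while the sum of the $n-1$ smallest eigenvalues of $D^2\psi(x)$ is positive. Subtracting a constant and $|\cdot-x|^4$, we may assume that the maximum is strict and equals zero. Choose a ball $B=B(x,R)$ to which Proposition 6.2 applies, so small that the sum stays positive on $B$ and $\psi<0$ on $Z'\cap\overline B\setminus\{x\}$.

The matrix $I-\bar A$ is nonnegative and has trace at most one, so $\bar A:D^2\psi\ge0$ in $B$. Let $\eta\in C_c^\infty(B)$ equal $1$ near $x$, and put $f:=\eta\,(\psi+\beta)_+^3$. For small $\beta>0$, the function $f$ agrees with $(\psi+\beta)_+^3$ in a neighborhood of $Z'\cap B$. Thus $\bar A:D^2f\ge0$ $\vartheta$-a.e., and (6.2) gives $\beta^3\le0$, a contradiction.

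For the density bound, use (6.2) with $f=1$ on $B(x,R/2)$ and $|D^2f|\le CR^{-2}$. Together with the growth of $\vartheta$, this gives, for all small $R$,
$$R^2\le C(n)\,\vartheta\big(B\setminus B(x,R/2)\big)\le C(n)R^{3-n}\,\mathcal H^{n-1}(\Lambda_c\cap B).$$

So $Z'$ is minimal in the barrier sense in $U$, and (6.1) holds. Now let $U$ run through an exhaustion of $\Omega$. A subsequence of the sets $Z'$ converges locally in the Hausdorff sense, and the limit is the required set $Z$. ∎

## 7. A maximum principle for the singularities

Sets that are minimal in the barrier sense are never compact. Every singularity of $u$ therefore leaves a trace on the boundary values, and we obtain interior regularity from conditions on these values alone.

**Theorem 7.1.** *Let $\Omega$ be bounded, and let $u$ be of least gradient in $\Omega$. Suppose that $u$ has an essential limit $f(x)$ at every $x\in\partial\Omega$. Then $u$ is continuous on $\overline\Omega$.*

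*Suppose in addition that either $n=2$ and $f$ is injective, or $n\ge3$ and $\mathcal H^{n-3}(f^{-1}(c))<\infty$ for every $c\in\mathbb R^N$. Then $u$ is locally Lipschitz in $\Omega$.*

*Proof.* A hypersurface $\Sigma_i$ of Theorem 5.1 would accumulate at some $x\in\partial\Omega$, giving $a_i^+=f(x)=a_i^-$. Hence $S_u$ is empty.

Suppose that $u$ is not locally Lipschitz. Let $c$ and $Z$ be given by Theorem 6.1, and put $K:=f^{-1}(c)$. Then $\overline Z\subset Z\cup K$, and $K$ is nonempty because $Z$ is not compact.

If $n=2$, then $K=\{y\}$. The function $|x-y|^2$ attains a maximum on $Z$, contrary to Definition 2.2.

If $n=3$, then $K$ is finite, and we put $V(x):=-\sum_{y\in K}\log|x-y|$. If $n\ge4$, then $K$ has zero capacity for the kernel $|x|^{3-n}$. By Evans' theorem, $K$ carries a finite measure whose potential $V$ for this kernel is infinite on $K$; see [L, Chapter III].

In both cases $V$ is smooth off $K$ and tends to $+\infty$ at $K$. A direct computation with the kernel shows that $D^2V$ has nonpositive trace on every hyperplane. Thus $\psi:=|x|^2-V$ attains a maximum on $Z$, while $D^2\psi$ has trace at least $2(n-1)$ on every hyperplane. This again contradicts Definition 2.2. ∎

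The second part of Theorem 7.1 requires no modulus of continuity for $f$ and no regularity of $\partial\Omega$. It applies, for example, whenever the boundary values of $u$ form a topological embedding of $\partial\Omega$.
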